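\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\sgn}{sgn}

\title{On Preiss' density theorem for cubes in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Radon measure in $\R^3$ is $2$-rectifiable whenever its $2$-density, computed with cubes in place of Euclidean balls, exists and is positive and finite almost everywhere. This solves the two-dimensional density problem in $\ell^3_\infty$, where Lorent had treated the case of locally uniform measures. The main step is a rigidity theorem for $2$-uniform measures in $\ell^3_\infty$ which resemble a Lipschitz surface at large scales. It rests on two maximum principles for the supports of such measures, one of which comes from a third order expansion of the mass of small cubes.
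\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a Borel measure on a metric space. The {\it $s$-density} of $\mu$ at a point $x$ is the limit of $r^{-s}\mu(B(x,r))$ as $r\to0$, when this limit exists. The measure is {\it $s$-uniform} if this ratio equals one and the same positive constant for all $x\in\spt\mu$ and all $r>0$.

In Euclidean space, the existence of a positive and finite $s$-density almost everywhere forces $s$ to be an integer, by Marstrand's theorem \cite{mar}, and forces $\mu$ to be $s$-rectifiable, by Preiss' theorem \cite{pre}. Preiss shows that a uniform measure which is flat at infinity is flat. He does so by expanding Gaussian moments, which is possible because the square of the Euclidean norm is a quadratic polynomial. The recent simplified proof of Pigati \cite{pig} also uses Gaussian averages, and the fourth power of the Kor\'anyi norm plays a similar role in Merlo's extension to Heisenberg groups \cite{mer}.

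Much less is known for other norms on $\R^n$. The usual test case is $\ell^3_\infty$, whose balls are the closed cubes
$$
Q(x,r)=\{y\in\R^3:\|y-x\|\le r\},\qquad \|x\|=\max_i|x_i|.
$$
Lorent proved that locally $2$-uniform measures in $\ell^3_\infty$ are rectifiable \cite{lor1}, and he extended Marstrand's theorem to polytopes in the range $s\le2$ \cite{lor2}. Wilson \cite{wil} studied sets of Hausdorff density one in strictly convex spaces. Lorent's first theorem shows that the tangents of a measure with cube density are rectifiable. This does not imply rectifiability of the measure itself: a tangent could, for instance, consist of many small closed surfaces arranged along a plane. Thus it leaves the following question open.

\begin{question}\label{question}
Does the existence of a positive and finite $2$-density with respect to cubes imply rectifiability in $\R^3$?
\end{question}

We show that it does.

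\begin{theorem}\label{thmA}
Let $\mu$ be a Radon measure on $\R^3$ such that $\lim_{r\to0}r^{-2}\mu(Q(x,r))$ exists and lies in $(0,\infty)$ for $\mu$-almost every $x$. Then $\mu$ is $2$-rectifiable.
\end{theorem}

Preiss' rigidity statement is false for cubes. Indeed, the graph of any $1$-Lipschitz function $(\R^2,\|\cdot\|)\to\R$ carries a $2$-uniform measure. We call such a graph, over any of the three coordinate planes, a {\it coordinate graph}. To describe the correct replacement we need a second family of surfaces. Put
\begin{equation}\label{eq:K}
w=(1,1,1),\qquad K=\{v\in\R^3: v_i+v_j\le0\text{ for all }i\ne j\}.
\end{equation}
The cone $K$ is generated by $(1,-1,-1)$, $(-1,1,-1)$ and $(-1,-1,1)$. A {\it hexagonal surface} is a graph over $w^\perp$, in the direction $w$, no two points of which differ by a vector in $\inter K$. We use the same name for the images of such graphs under sign changes of the coordinates. A {\it standard surface} is a coordinate graph or a hexagonal surface. Every plane is standard, and standard surfaces are uniformly bi-Lipschitz images of $\R^2$.

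\begin{theorem}\label{thmB}
Let $\nu$ be a $2$-uniform measure in $\ell^3_\infty$. If some tangent measure of $\nu$ at infinity has a standard surface as its support, then $\spt\nu$ is a standard surface.
\end{theorem}

Theorem \ref{thmA} follows from a local version of Theorem \ref{thmB} by the connectedness argument of Preiss, Lorent's theorem \cite{lor1}, and a rectifiability criterion of Bate \cite{bate}. Our arguments are specific to dimension three, and we make no claim about $\ell^n_\infty$ for $n\ge4$.

We end the introduction with a sketch of the proof of Theorem \ref{thmB}. Write $X=\spt\nu$. In Section \ref{sec:graphs} we prove that either $X$ is a coordinate graph, or $X$ meets all six faces of every cube centered on $X$. The tool here is that squares tile the plane, so that the masses of small cubes can exhaust the mass of a large one.

In Section \ref{sec:ridge} we assume the second alternative and show that the coordinate projections of $X$ have no holes. At the rim of a hole, $X$ would fold along a plane $x_i\pm x_j=c$. A curved fold is excluded by expanding the mass of small cubes, in the spirit of Kowalski and Preiss \cite{kp}. A fold along a flat facet is excluded by further tiling arguments.

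In Section \ref{sec:hex} we deduce that $X$ is trapped between two hexagonal surfaces, both contained in $X$. If they were different, a small cube centered at a point where they separate would have too much mass.

\section{Background}\label{sec:background}

\subsection{Uniform measures}
We use the maximum norm $\|\cdot\|$ in both $\R^2$ and $\R^3$, and Lipschitz constants refer to it. Closed squares with sides parallel to the axes are denoted $S(p,r)$. We write $x=(x',x_3)$ and $\pi(x)=x'$. Planar Lebesgue measure is $\cL$, and $|A|=\cL(A)$.

From now on {\it uniform} means that
$$
\nu(Q(x,r))=4r^2\qquad\text{for all }x\in X:=\spt\nu\text{ and }r>0.
$$
The boundaries of these cubes are then $\nu$-null. Uniform measures with $0\in X$ form a weakly compact family, and weak convergence in this family implies local Hausdorff convergence of supports. We put $\nu_{x,r}(A)=r^{-2}\nu(x+rA)$. A {\it blow-up} at $x\in X$ is a limit of $\nu_{x,r_j}$ with $r_j\to0$, and a {\it tangent measure at infinity} is such a limit with $r_j\to\infty$. We freely use translations, dilations and signed permutations of the coordinates.

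\begin{lemma}\label{lem:basic}
Let $\nu$ be uniform and let $F:\R^3\to\R^2$ be $1$-Lipschitz.
\begin{itemize}
\item[(a)] $|F(A)|\le\nu(A)$ for every Borel set $A\subset X$.
\item[(b)] If $x\in X$ and a closed set $A\subset Q(x,r)$ has $\nu(A)\ge4r^2$, then $X\cap\inter Q(x,r)\subset A$.
\item[(c)] If $E\subset X$ is relatively open and $F_\#(\nu|_E)\le\cL$, then $F|_E$ is injective, open and locally isometric.
\item[(d)] If $X$ lies in a plane near $x\in X$, then it coincides with that plane near $x$. If $\pi$ is isometric on a neighborhood of $x$ in $X$, then it maps that neighborhood onto a neighborhood of $x'$.
\end{itemize}
\end{lemma}

\begin{proof}
By Vitali's theorem, $A$ is covered up to a $\nu$-null set by disjoint cubes centered on $X$ whose total mass is close to $\nu(A)$. The null set is also $\cH^2$-null, and $F(Q(x,r))\subset S(F(x),r)$. This gives (a). Part (b) holds because $\inter Q(x,r)\setminus A$ is an open null set.

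For (c), let $x\in E$ and let $r$ be small. The set $X\cap Q(x,r)$ uses all the mass available over $S(F(x),r)$. So it maps onto this square, and no other point of $E$ maps into its interior.

In both cases of (d) we have, locally, a measure on a normed plane which gives mass $4r^2$ to small balls centered on its support. By differentiation it is the restriction to its support of the multiple of area with the same property. If an open Euclidean disc in the complement touched the support, small balls at the point of contact would have mass at most $(2+o(1))r^2$.
\end{proof}

We call $x\in X$ {\it regular} if, near $x$, the set $X$ is the graph of a $1$-Lipschitz function over an open subset of a coordinate plane. The following consequence of the triangle inequality will be used several times.
\begin{equation}\label{eq:rect}
\parbox{0.85\textwidth}{If $G$ is $1$-Lipschitz and $G(q)-G(p)=q_1-p_1\ge|q_2-p_2|$, then $G(y)-y_1$ is constant on the (possibly degenerate) rectangle with sides of slopes $\pm1$ and opposite vertices $p,q$.}
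\end{equation}
In particular, $x$ is regular if it has a neighborhood in $X$ isometric to an open subset of $(\R^2,\|\cdot\|)$. Indeed, along each of the two axes through the corresponding point of the plane some coordinate of $\R^3$ has slope $\pm1$, and \eqref{eq:rect} applies to these two coordinates.

\begin{lemma}\label{lem:planar}
Let $\sigma$ be a locally finite measure defined near a square $S\subset\R^2$, and let $q\in\partial S$. Then $\sigma=\cL$ near $q$ in each of the following cases.
\begin{itemize}
\item[(a)] The point $q$ is not a vertex, $\sigma\ge\cL$ on $S$ near $q$, and $\sigma(\inter T)=|T|$ for all small squares $T$ near $q$ which are centered in $S$ and meet $\partial S$.
\item[(b)] The point $q$ is a vertex, $\sigma=\cL$ in a neighborhood of $S\setminus\{q\}$, and $\sigma(\inter T)=|T|$ for all translates $T$ of $S$ close to $S$.
\end{itemize}
\end{lemma}

\begin{proof}
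In (a), let the side through $q$ lie on $\{y_1=0\}$, with $S$ to its left. Squares contained in $S$ show that $\sigma=\cL$ on $\inter S$ near $q$. The other squares give $\sigma([0,\tau)\times J)=\tau\,{\rm length}(J)$ for open intervals $J$ of length at least $2\tau$. Taking differences removes the restriction on the length.

In (b), let $q$ be the upper right vertex and let $N$ be a small neighborhood of $q$. Then $(\sigma-\cL)(N\cap\{y_1<p_1,\ y_2<p_2\})=0$ for all $p$ close to $q$, and the claim follows by taking mixed differences.
\end{proof}

\subsection{Potentials}
A {\it ridge plane} is a plane $\{x_i\pm x_j=c\}$ with $i\ne j$. For $0\le\psi\in C_c^\infty(0,\infty)$ put
\begin{equation}\label{eq:u}
u(p)=-\int_0^\infty\psi(r)\,\nu(Q(p,r))\,dr=\int\Psi(\|p-y\|)\,d\nu(y),\qquad\Psi(r)=-\int_r^\infty\psi .
\end{equation}
This function is constant on $X$. It is Lipschitz and semiconvex, since $\Psi$ is smooth and nondecreasing and the norm is convex. Its one-sided derivative at $x$ in the direction $v$ is
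\begin{equation}\label{eq:L}
L_x(v)=\int\psi(\|x-y\|)\max\bigl\{\sgn(x_i-y_i)\,v_i:\ |x_i-y_i|=\|x-y\|\bigr\}\,d\nu(y).
\end{equation}
Thus $L_x$ is convex and piecewise linear. It is linear if the ridge planes through $x$ carry no mass where $\psi(\|x-y\|)\ne0$, and in that case $u$ is strictly differentiable at $x$.

\begin{lemma}\label{lem:implicit}
Let $x\in X$ and suppose that $L_x(-e)<0$ for some $\psi$ and some vector $e$. Then, near $x$, the set $X$ coincides with $\{u=u(x)\}$ and is a Lipschitz graph in the direction $e$ over an open set. Every blow-up at $x$ has support $\{L_x=0\}$.
\end{lemma}

\begin{proof}
All subgradients $\xi$ of $u$ at points near $x$ satisfy $\xi\cdot e\ge c>0$. So the level set is a Lipschitz graph containing $X$, and blow-ups at $y\in X$ near $x$ are carried by the polyhedral graph $\{L_y=0\}$.

A uniform measure carried by a polyhedral graph has the whole graph as its support. Indeed, by Lemma \ref{lem:basic}(d) each open face is either contained in the support or disjoint from it. By the same lemma, applied at a point of the common edge, two adjacent faces behave alike.

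If $X$ did not fill the level set near $x$, its projection along $e$ would be touched by an open disc in the complement. A blow-up at the point of contact would omit half of a polyhedral graph, which is impossible.
\end{proof}

\subsection{Tangent measures and rectifiability}
Let $\mu$ be as in Theorem \ref{thmA}, with density $4\theta(x)$. Let $\mathcal T_x$ be the set of limits of $\theta(x)^{-1}\mu_{x,r_j}$ with $r_j\to0$. For $\mu$-almost every $x$, each $\nu\in\mathcal T_x$ is uniform, contains $0$ in its support, and has all its blow-ups in $\mathcal T_x$. See \cite[Chapter 14]{mat}; the proofs there apply to any norm. We use two further results.

\begin{theorem}[Lorent \cite{lor1}]\label{thm:lorent}
Every $2$-uniform measure in $\ell_\infty^3$ is $2$-rectifiable. In particular it has a blow-up whose support is a plane.
\end{theorem}

\begin{theorem}[Bate \cite{bate}]\label{thm:bate}
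Let $E$ be an $\cH^n$-measurable subset of a complete metric space with $\cH^n(E)<\infty$. Suppose that at $\cH^n$-almost every $x\in E$ the lower $n$-density of $E$ is positive, and there is $K_x$ such that every tangent measure of $\cH^n|_E$ at $x$ is supported on a $K_x$-bi-Lipschitz copy of $\R^n$. Then $E$ is $n$-rectifiable.
\end{theorem}

Here the support is required to be the whole bi-Lipschitz copy. Tangents in \cite{bate} are pointed measured Gromov--Hausdorff limits. For $E\subset\R^3$ each of them is, by compactness, isometric to an ordinary tangent measure.

\section{Densities and measures close to a standard surface}\label{sec:main}

Let $\cG$ be the set of uniform measures whose support is a standard surface through $0$. It is compact and invariant under $\nu\mapsto\nu_{0,r}$. Fix a metric $d$ which induces weak convergence of Radon measures. Both theorems follow from the next statement, which is proved in Section \ref{sec:hex}.

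\begin{proposition}\label{prop:eps}
There is $\epsilon>0$ with the following property. If $\nu$ is uniform, $0\in X$ and $d(\nu,\cG)\le\epsilon$, then $X$ coincides with a standard surface in $Q(0,\epsilon)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmB}]
We prove slightly more:
\begin{equation}\label{eq:more}
\text{if $0\in X$ and $d(\nu_{0,R_j},\cG)\le\epsilon$ for some $R_j\to\infty$, then $\nu\in\cG$.}
\end{equation}
By Proposition \ref{prop:eps}, $X$ coincides with a standard surface $Y_j$ in $Q(0,\epsilon R_j)$. A subsequence of the $Y_j$ converges to a standard surface, which must be $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We follow Preiss \cite{pre}. Fix a typical point $x$ and let $h(r)=d(\theta(x)^{-1}\mu_{x,r},\cG)$. This function is continuous, and $\liminf_{r\to0}h(r)=0$ by Theorem \ref{thm:lorent}.

Suppose that $\mathcal T_x\not\subset\cG$. Since $\mathcal T_x$ is invariant under dilations, \eqref{eq:more} gives $\limsup_{r\to0}h(r)>\epsilon$. Hence there are $r_j<R_j$ with $R_j\to0$, $h(R_j)\to0$, $h(r_j)=\epsilon$ and $h\le\epsilon$ on $[r_j,R_j]$. As $\cG$ is compact and invariant under dilations, $R_j/r_j\to\infty$. A limit $\nu$ of $\theta(x)^{-1}\mu_{x,r_j}$ then satisfies $d(\nu,\cG)=\epsilon$ and $d(\nu_{0,R},\cG)\le\epsilon$ for all $R\ge1$. This contradicts \eqref{eq:more}, so $\mathcal T_x\subset\cG$.

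The density assumption implies that $\mu$ is a countable sum of measures $f\cH^2|_E$ on disjoint sets $E$, with $\cH^2(E)<\infty$ and $0<f<\infty$. At almost every point of such a set its lower density is positive, and the tangent measures of $\cH^2|_E$ are multiples of elements of $\mathcal T_x$. Theorem \ref{thm:bate} completes the proof.
\end{proof}

\section{Uniform measures and coordinate graphs}\label{sec:graphs}

\begin{proposition}\label{prop:faces}
Let $\nu$ be uniform. Either $X$ is a coordinate graph, or
\begin{equation}\label{eq:faces}
\text{$X$ meets each of the six closed faces of every cube centered on $X$.}
\end{equation}
\end{proposition}

The proof uses the following continuation lemma, which we establish afterwards.

\begin{lemma}\label{lem:cont}
Suppose that $X$ contains the graph of a $1$-Lipschitz function $g$ defined near $0\in\R^2$, with $g(0)=0$ and $g(p)<\|p\|$ for small $p\ne0$. Then $X$ is a coordinate graph.
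\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:faces}]
Call $x\in X$ a {\it summit} if there is $\kappa<1$ such that $y_3-x_3\le\kappa\|y'-x'\|$ for all $y\in X$ near $x$. Call a pair $y,z\in X$ {\it steep} if $y_3-z_3>\|y'-z'\|$.

Suppose that $0\in X$ and that $X$ misses the top face of $Q(0,r)$. For $\kappa<1$ close to $1$, the function $y_3-\kappa\|y'\|$ attains its maximum over $X\cap\{y_3\le r\}$ at a point with $y_3<r$. That point is a summit. If some summit has a neighborhood without steep pairs, then $X$ is a $1$-Lipschitz graph near it by Lemma \ref{lem:basic}(d), and Lemma \ref{lem:cont} applies. So we assume that steep pairs accumulate at every summit.

\smallskip
{\it Step 1: a better summit.} Normalize a summit so that it is $0$ and $y_3\le\kappa\|y'\|$ on $X\cap Q(0,1)$. Take a steep pair $y,z$ very close to $0$. For $\lambda<1$ let $x$ maximize $x_3-\lambda\|x'-z'\|$ over $X\cap Q(0,1)$. If $\lambda$ is close enough to $1$, then $x$ is close to $0$, the pair $x,z$ is steep, and
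$$
p_3-x_3\le\lambda\|p'-x'\|\qquad\text{for all }p\in X\cap Q(x,\tfrac12).
$$
Choose $\psi$ supported in $(0,\frac12)$ with $\psi(\|x-z\|)>0$. In \eqref{eq:L} the term $-v_3$ never occurs, while $v_3$ is the only term near $z$. Hence $L_x(-e_3)<0$, and $X$ is a Lipschitz graph over the horizontal plane near the summit $x$, by Lemma \ref{lem:implicit}.

Repeat the construction inside this graph, where vertical planes are null. For the new summit $x$ we obtain
\begin{equation}\label{eq:Lsummit}
L_x(v)=\xi\cdot v+\sum_\zeta m_\zeta\,(v_3-\zeta\cdot v')_+,\qquad\xi_3>0.
\end{equation}
Here $\zeta$ runs over the four vertices of $\Lambda=\{\eta\in\R^2:|\eta_1|+|\eta_2|\le1\}$. The numbers $m_\zeta$ are nonnegative, and $m_\zeta>0$ only if the plane $x+\{v_3=\zeta\cdot v'\}$ has positive measure. The cone $C=\{L_x=0\}$ supports a uniform measure. It is the graph of a concave piecewise linear function $h\le\lambda\|\cdot\|$.

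\smallskip
{\it Step 2: some face of $C$ has its gradient in $\inter\Lambda$.} Suppose first that $C$ contains a steep pair, and apply Step 1 to $C$. A plane of positive measure now contains a face, so $C$ lies below it by concavity. Thus the sum in the analogue of \eqref{eq:Lsummit} vanishes on the tangent cone of $C$ at the new summit. That tangent cone is therefore a plane, and it belongs to a face with gradient in $\inter\Lambda$.

Suppose next that $h$ is $1$-Lipschitz and that all its gradients lie on $\partial\Lambda$. Their convex hull $\Delta$ meets $\inter\Lambda$, because $h\le\lambda\|\cdot\|$. We claim that
\begin{equation}\label{eq:opposite}
h(1,\iota)=h(-1,-\iota)=-1\qquad\text{for some }\iota=\pm1.
\end{equation}
This is clear if $\Delta=\Lambda$. Otherwise some edge of $\Delta$ (or $\Delta$ itself, if it is a segment) meets $\inter\Lambda$. The corresponding edge of $C$ lies in a plane $\{v_3=\zeta\cdot v'\}$, since $L_x$ is locally linear off these planes. So $\zeta$ is on the line through that edge of $\Delta$, and is one of its endpoints. Say $\zeta=(1,0)$. The other endpoint $\eta\in\partial\Lambda$ has $\eta_1\le0$, so $\eta\cdot(1,\iota)=-1$ for some $\iota$. Since $h(p)=\min_{\eta\in\Delta}\eta\cdot p$, this proves \eqref{eq:opposite}.

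At the points $(1,\iota,-1)$ and $(-1,-\iota,-1)$ of $C$ the sum in \eqref{eq:Lsummit} vanishes. Hence $\xi$ is orthogonal to both, which contradicts $\xi_3>0$.

\smallskip
{\it Step 3.} The semiconvex functions $(u(x+rv)-u(x))/r$ converge to $L_x$. Near a generic point of the face found in Step 2 the limit is linear, so their subgradients converge uniformly there. Thus an open piece of $X=\{u=u(x)\}$ is a graph with Lipschitz constant less than $1$, and Lemma \ref{lem:cont} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cont}]
Suppose that $g$ has a $1$-Lipschitz extension to $S_R=S(0,R)$ whose graph $\Gamma$ lies in $X$. Then $-R\le g<R$. By Lemma \ref{lem:basic}(a) and $\nu(Q(0,R))=4R^2$ we have $\pi_\#(\nu|_\Gamma)=\cL|_{S_R}$, and $X\cap\inter Q(0,R)\subset\Gamma$.

To a square $T=S(q,\rho)$ with $q\in S_R$ we associate the cube $\widehat T=Q((q,g(q)),\rho)$. Since $g$ is $1$-Lipschitz, $T\subset T'$ implies $\widehat T\subset\widehat{T'}$, and
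\begin{equation}\label{eq:new}
\nu(\widehat T\setminus\Gamma)=|T\setminus S_R|.
\end{equation}

Fix $q_0\in\partial S_R$. By symmetry we may assume that it lies on the upper half of the right side. Fix a small $\delta\ll R$ and let $P_0=S((-\delta,-\delta),R+\delta)$. This square contains $S_R$ and shares its upper right vertex. The top of $\widehat{P_0}$ is at height at least $R$. Its bottom is below $-R$, because $g(-\delta,-\delta)<\delta$. So there is an open interval $I\ni g(q_0)$ which lies in the range of heights of $\widehat P$ for every square $P$ close to $P_0$. Let $\sigma=\pi_\#(\nu|_{\R^2\times I})$.

Let $T$ be a small square near $q_0$, centered in $S_R$, of one of two kinds:
\begin{itemize}
\item[(i)] $T$ meets the right or the upper side of $S_R$, and is much smaller than its distance to the vertices;
\item[(ii)] $q_0$ is the vertex, and the distance from $q_0$ to the upper right vertex of $T$ is much smaller than the radius of $T$.
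\end{itemize}
Choose $P\supset T$ close to $P_0$ so that in case (i) the outer side of $T$ lies in $\partial P$, and in case (ii) $T$ and $P$ have the same upper right vertex.

The set $P\setminus S_R$ is a union of at most four thin strips. It can be covered by nonoverlapping squares $T_1=T,T_2,\dots,T_N$ which are contained in $P$ and centered in $S_R$. To see this, place a square in each corner of $P$, of radius $3\delta$ unless it is $T$. Then fill each strip with a row of squares whose radii lie between the width of the strip and the radii of the adjacent corner squares.

By \eqref{eq:new} and Lemma \ref{lem:basic}(b), $X\cap\inter\widehat P\subset\Gamma\cup\bigcup_k\widehat{T_k}$. Hence every point of $X$ in $\inter T\times I$ belongs to $\widehat T$, and
$$
\sigma(\inter T)=|T|.
$$
Lemma \ref{lem:planar}(a) now gives $\sigma=\cL$ near the points of $\partial S_R$ close to $q_0$, other than the vertex. If $q_0$ is the vertex, a square $T\subset S_R$ of kind (ii) with vertex $q_0$ has $\sigma=\cL$ in its interior, and Lemma \ref{lem:planar}(b) applies to $T$. In either case $\sigma=\cL$ near $q_0$.

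By Lemma \ref{lem:basic}(c), $X$ is a $1$-Lipschitz graph over the horizontal plane near every point of $\Gamma$. By compactness, $g$ extends to a larger square. The set of admissible $R$ is also closed, so $X$ contains an entire $1$-Lipschitz graph. It equals this graph by Lemma \ref{lem:basic}(b).
\end{proof}

\section{Uniform measures and ridge planes}\label{sec:ridge}

Throughout this section $\nu$ is uniform and satisfies \eqref{eq:faces}. Iterate \eqref{eq:faces} with small radii and pass to the limit. This shows that each point of $X$ is the initial point of a $1$-Lipschitz curve in $X$ along which a prescribed function $\pm x_i$ increases at unit rate. We call it a {\it $(\pm x_i)$-ray}.

\begin{proposition}\label{prop:holes}
Let $\Omega\subset\R^2$ be open and connected, and let $I$ be a compact interval such that $X\cap(\Omega\times\partial I)=\emptyset$. Then $\pi(X\cap(\Omega\times I))$ is either empty or all of $\Omega$. The same holds for the other two coordinate projections.
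\end{proposition}

We use the coordinates
$$
t=\tfrac12(x_1+x_2),\quad s=\tfrac12(x_1-x_2),\quad z=x_3,\qquad\|x\|=\max(|t|+|s|,|z|).
$$
Points of the ridge plane $H=\{s=0\}$ are written $(t,z)$. Let $O$ be the set of points of $H$ near which $X$ coincides with $H$. The reflections $t\mapsto-t$, $s\mapsto-s$ and $z\mapsto-z$ are symmetries of the cube.

\begin{lemma}\label{lem:five}
Suppose that $X$ contains the center and the four vertices of the square $S(0,r)\subset H$. Then every $y\in X$ with $\|y\|<2r$, $|t|<r$ and $|t|+|z|<2r$ lies in $H$, and hence in $O$.
\end{lemma}

\begin{proof}
The cubes of radius $r$ about the four vertices do not overlap and lie in $Q(0,2r)$. By Lemma \ref{lem:basic}(b) they cover $X\cap\inter Q(0,2r)$, so $x_1x_2\ge0$ on this set.

Suppose that $y\notin H$. By symmetry assume $y_1>y_2\ge0$. Follow a $(-x_2)$-ray from $y$ for a time slightly larger than $y_2$. At the endpoint $x_2<0<x_1$, and the assumptions on $y$ put this point in $\inter Q(0,2r)$. This is a contradiction. The last assertion is Lemma \ref{lem:basic}(d).
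\end{proof}

\begin{lemma}\label{lem:segment}
Suppose that $X$ contains $\{aw:a\in J\}$, where $J$ is an open interval. Let $F=(M,m)$, where $M(x)=\max_ix_i$ and $m(x)=\min_ix_i$.
\begin{itemize}
\item[(a)] $F_\#\nu=2\cL$ on $\{M>m,\ \frac12(M+m)\in J\}$.
\item[(b)] Near each regular point of the segment, $X$ is invariant under translations in the direction $w$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $Q(aw,r)=\{M\le a+r,\ m\ge a-r\}$, we have $\nu\{M\le\alpha,\ m\ge\beta\}=(\alpha-\beta)^2$ in the stated range. Mixed differences give (a).

For (b), let the point be $0$ and write $X$ locally as the graph of a $1$-Lipschitz function $G$. From $G(a,a)=a$ we get $\min(p_1,p_2)\le G(p)\le\max(p_1,p_2)$. Fix a small $\ell$, and let $q$ be a point of differentiability of $G$ with $\|q\|\ll\ell$; say $q_1\le q_2$.

By following rays in both directions we obtain a $1$-Lipschitz path through $q$, from a point $q^-$ to a point $q^+$, along which $G$ increases at unit rate from $G(q)-\ell$ to $G(q)+\ell$. If the path reaches the diagonal, we continue it along the diagonal. So we may assume that it stays in $\{p_1\le p_2\}$, where $p_1\le G\le p_2$. Then $q^+_2$ is close to $\ell$ and $q^-_1$ is close to $-\ell$. Thus neither coordinate of $q^+-q^-$ equals $-2\ell$, and one of them equals $2\ell$.

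By \eqref{eq:rect}, $G$ has slope $1$ on a nondegenerate segment of direction $(1,1)$ containing $q$. Hence $(\partial_1+\partial_2)G=1$ almost everywhere near $0$.
\end{proof}

The next two lemmas describe the flat part of $X$ and the points where $X$ touches $H$ from one side.

\begin{lemma}\label{lem:diamond}
If $\{0\}\times(-1,1)\subset O$, then $O$ contains the diamond $D=\{|t|+|z|<1\}$. Near each point of an open side of $D$, the set $X$ is invariant under translations along that side. It is mapped isometrically onto an open set by $(t-|s|,z)$ near such a point on a left side, and by $(t+|s|,z)$ near such a point on a right side.
\end{lemma}

\begin{lemma}\label{lem:top}
If $x\in X\cap H$ and $s\le0$ on a neighborhood of $x$ in $X$, then $x\in\overline O$.
\end{lemma}

We postpone their proofs and first deduce the proposition.

\begin{proof}[Proof of Proposition \ref{prop:holes}]
The set $A=\pi(X\cap(\Omega\times I))$ is closed in $\Omega$. Suppose that it is nonempty and proper. Then some segment in $\Omega$ of slope $\pm1$ leads from a point outside $A$ to a point of $A$. By symmetry we may assume that $t$ is constant and $s$ decreases along it.

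Slide a small closed square, with sides parallel to the $t$- and $s$-axes, along this segment until it first touches $A$. The contact is on its leading side, which we place in $\{s=0\}$. We may assume that there is a contact point in the interior of that side. Indeed, from a point over its right endpoint a $(-x_2)$-ray has $s$ nondecreasing and $t$ nonincreasing, so its projection must move along the side; at the left endpoint we use an $x_1$-ray.

By Lemma \ref{lem:top} there is a point of $O$ over the open leading side, with $z\in I$. Take the maximal open segment in $O$ through this point parallel to the $z$-axis. Its endpoints have $z\in\inter I$, so $s\le0$ on $X$ near both of them. Normalize the segment to be $\{0\}\times(-1,1)$, and apply Lemma \ref{lem:diamond}.

Along each open side of $D$ the germ of $X$ is that of a single cylinder. Each side ends at $(0,1)$ or $(0,-1)$, so $s\le0$ on this cylinder. Hence it is a $1$-Lipschitz graph over the $(x_1,z)$-plane for a left side, and over the $(x_2,z)$-plane for a right side. For the upper left side, for example, it has the form
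$$
x_2=x_1+\gamma(z-x_1-1),
$$
where $\gamma$ vanishes for negative arguments. The Lipschitz condition reads $|1-\gamma'|+|\gamma'|\le1$, so $0\le\gamma'\le1$. Consequently each open side either lies in $O$, or is {\it bent}, by which we mean that $s<0$ immediately beyond it.

If both upper sides were in $O$, we could apply Lemma \ref{lem:five} to a small square centered on the $z$-axis whose upper vertices lie just beyond them. This would give $(0,1)\in O$, which is false. So one upper side is bent, and likewise one lower side. Up to symmetry there are two cases.

\smallskip
{\it Case 1: both left sides are bent.} Let $p=(-\frac14,0)$ and let $r$ be slightly larger than $\frac38$. The cube $Q(p,r)$ contains four points of $X$ with $(x_1,z)=(-\frac14\pm r,\pm r)$. Two of them are in $D$, and the other two lie just beyond the left sides and have $x_2>x_1$. The cubes of radius $r$ about these points do not overlap and lie in $Q(p,2r)$, so they cover $X\cap\inter Q(p,2r)$. None of them reaches the plane $x_2=-\frac14-2r$. This contradicts \eqref{eq:faces} for a cube about $p$ of radius slightly less than $2r$.

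\smallskip
{\it Case 2: the upper left and the lower right sides are bent.} Both are parallel to $w$. Move the midpoint of the first to the origin, so that the midpoint of the second is $y_0=(1,1,-1)$. A neighborhood $E_0$ of $y_0$ in $X$ is given by
$$
x_1=x_2-\gamma_0(x_2-x_3-2),
$$
where $0\le\gamma_0'\le1$ and $\gamma_0$ is positive exactly for positive arguments. On $E_0$ the map $F$ of Lemma \ref{lem:segment} equals $(x_2,x_3)$, so $E_0$ contributes $\cL$ to $F_\#\nu$ near $(1,-1)$. The rest of $X$ contributes the other copy of $\cL$. Since $F$ is proper, Lemma \ref{lem:basic}(c) gives a relatively open set $E_1\subset X$, disjoint from $E_0$, which $F$ maps homeomorphically onto a neighborhood of $(1,-1)$. Fix a small square $T$ about $(1,-1)$.

Since the first side is bent, $X$ contains segments of a fixed length, parallel to $w$, centered at points $c=(0,c_2,c_3)$ arbitrarily close to $0$ with $c_2>0$. Put $F^c(x)=F(x-c)$. By Lemma \ref{lem:segment}(a), $F^c_\#\nu(T)=2|T|$.

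For small $c$ we have $F^c(E_1)\supset T$ by Brouwer's theorem, so $E_1$ contributes at least $|T|$, by Lemma \ref{lem:basic}(a). On $E_0$,
$$
F^c=\bigl(x_2-\min\{\gamma_0(x_2-x_3-2),\,c_2\},\ x_3-c_3\bigr).
$$
So the preimage of each row of $T$ is longer than the row by $c_2$, and $E_0$ contributes more than $|T|$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:diamond}]
We begin with a square $S=S(0,r)\subset X\cap H$ and a point $y$ on its right side. Suppose that either $y$ is not a vertex, or $y$ is a vertex and $S\setminus\{y\}\subset O$. We claim that $\Phi=(t+|s|,z)$ maps a neighborhood of $y$ in $X$ isometrically onto an open set. In particular $y$ is then regular.

In the first case, Lemma \ref{lem:five} shows that points of $X$ near $y$ satisfy $t\ge r$ or $s=0$. So, on $X$ near $y$, the small cubes centered in $S$ are exactly the preimages of squares under $\Phi$. In the second case, Lemma \ref{lem:five} gives $X\cap Q(0,r)=S$. So the points of $X$ close to $Q(0,r)$ either lie in $H$ or are close to $y$, and the same statement holds for cubes of radius $r$ centered in $H$ near $0$. The claim follows from Lemma \ref{lem:planar} and Lemma \ref{lem:basic}(c).

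For $\eta>0$ let $D_h=\{|t|\le h,\ |z|+(1+\eta)|t|\le1-\eta\}$. Then $D_h\subset O$ for small $h$. Let $0<h<(1-\eta)/(1+\eta)$ and suppose that $D_{h'}\subset O$ for all $h'<h$. We show that each point $y$ of the right side of $D_h$ is in $O$, treating first the interior points of that side and then its endpoints. The left side is symmetric. This will prove that $D\subset O$.

By the claim, $y$ is regular. Move it to the origin. Up to interchanging $x_1$ and $x_2$, the set $X$ is locally a $1$-Lipschitz graph $x_2=G(x_1,z)$. Short open segments issuing from $0$ in the directions $(-1,0)$ and $(-1,\pm1)$ lie in $O$. An $x_2$-ray of small length $\ell$ from $0$ ends over a point $p$ with $\|p\|\le\ell$ and $G(p)=\ell$. As $G(-\ell,0)=-\ell$, we have $p_1=\ell$.

If $|p_2|<\ell$, then $G=x_1$ near $0$ by \eqref{eq:rect}. Otherwise $X\cap H$ contains a diagonal segment with $0$ in its interior. By Lemma \ref{lem:segment}(b), $X$ is a cylinder along that segment near $0$. Its left half lies in $O$, so again $0\in O$.

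Finally, each point of an open side of $D$ is a vertex of a square whose other points lie in $D$. The remaining assertions follow from the claim and Lemma \ref{lem:segment}(b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:top}]
Suppose not. We work in a neighborhood of $x$ which misses $O$ and in which $s\le0$ on $X$; all kernels $\psi$ are supported at correspondingly small radii. There $H$ is $\nu$-null. Otherwise $X\cap H$ would have positive area, so it would contain the center and the vertices of a small square, and Lemma \ref{lem:five} would give a point of $O$.

Along an $x_1$-ray from $x$ the function $s$ is nondecreasing. So an initial arc $\Gamma$ of the ray lies in $H$, and is a $1$-Lipschitz graph $z=z(t)$. Let $e=(1,-1,0)$. For $y\in\Gamma$ the integrand in \eqref{eq:L} for $L_y(-e)$ is nonpositive almost everywhere. It is negative at points $p$ with $\psi(\|p-y\|)>0$ and $|p_3-y_3|<\|p-y\|$. Hence
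\begin{equation}\label{eq:lateral}
L_y(-e)<0\quad\text{as soon as $X$ contains one such point $p$.}
\end{equation}

\smallskip
{\it Case 1: $\Gamma$ contains a diagonal segment.} We may assume that it is parallel to $w$. Take $p\in X$ off its line and close to its midpoint, and let $y$ be the point of the segment with $y_3=p_3$. Move $y$ to the origin. By \eqref{eq:lateral} and Lemma \ref{lem:implicit}, $X$ is a Lipschitz graph over $H$ near $0$.

The segment divides this graph into two half-discs. The map $F=(M,m)$ sends their common diameter homeomorphically into the line $M=m$, and sends the rest into $\{M>m\}$. Hence the image of each half-disc contains a neighborhood of $0$ in $\{M\ge m\}$. By Lemma \ref{lem:basic}(a) and Lemma \ref{lem:segment}(a), each of them contributes exactly $\cL$ there, and Lemma \ref{lem:basic}(c) applies to both.

Glue the two inverse maps, after composing one with $(M,m)\mapsto(m,M)$. We obtain an injective, $1$-Lipschitz, measure preserving map from a square onto a neighborhood of $0$ in $X$. By Lemma \ref{lem:basic}(b) it is an isometry near $0$. So $0$ is regular.

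As in the proof of Lemma \ref{lem:segment}(b), the dependent coordinate lies between the two independent ones. Since $x_1\le x_2$ on $X$, the independent coordinates are not $x_1,x_2$. If they are $x_1,z$, then $x_2=x_1$ wherever $z<x_1$. If they are $x_2,z$, then $x_1=x_2$ wherever $z>x_2$. Either way we find points of $O$, a contradiction.

\smallskip
{\it Case 2: $\Gamma$ contains no diagonal segment.} Only countably many ridge planes have positive measure in our neighborhood, and each of them meets $\Gamma$ in a nowhere dense set. By Baire's theorem some interior point $y$ of $\Gamma$ lies on none of them. Other points of $\Gamma$ serve as $p$ in \eqref{eq:lateral}. Hence near $y$ the set $X$ is a graph $s=\varphi(t,z)\le0$ with Lipschitz constant as small as we wish.

We now restrict to such a neighborhood and shorten $\Gamma$. All ridge planes through points of $\Gamma$ are null there. So for every nonzero $\psi$ supported in a fixed interval $(0,r_0)$, the function $u$ is strictly differentiable at the points of $\Gamma$, with $\partial_su>0$. At these points $\varphi$ is strictly differentiable too, with gradient zero.

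At points of differentiability of $\varphi$, the mass of small cubes determines the density of $\nu$. We find $d\nu=\vartheta(\nabla\varphi)\,dt\,dz$, where
$$
\vartheta(\xi)=\frac4{|\{(t,z):|t|+|\xi_1t+\xi_2z|\le1,\ |z|\le1\}|}.
$$
As $\xi\to0$,
\begin{equation}\label{eq:theta}
\vartheta(\xi)=1+(1+o(1))N(\xi),\qquad N(\xi)=\frac12\int_{-1}^1|\xi_1+\zeta\xi_2|\,d\zeta .
\end{equation}
The images of $\nu$ under $(x_1,z)$ and $(x_2,z)$ have the bounded densities $\rho_1=\vartheta/(1+\varphi_t)$ and $\rho_2=\vartheta/(1-\varphi_t)$. Both are at least $1$, by Lemma \ref{lem:basic}(a). They are both equal to $1$ at a point of $X$ only if $\nabla\varphi=0$ there.

For $p=(t,z)\in H$ let $V(p,r)=\nu(Q(p,r))$. Let $G_i(\alpha,\beta)$ be the mass of $\{x_i\le\alpha,\ z\le\beta\}$ in our neighborhood, so that $\partial_\alpha\partial_\beta G_i=\rho_i$. If the distance from $p$ to $\Gamma$ is less than $r$, the cube meets $X$ in the set $\{x_1\ge t-r,\ x_2\le t+r,\ |x_3-z|\le r\}$, and no point of $X$ at these heights violates both of the first two conditions. Hence
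$$
V=G_2(t+r,z+r)-G_2(t+r,z-r)-G_1(t-r,z+r)+G_1(t-r,z-r).
$$
In the variables $a,b$ given by $t=a+b$ and $z=a-b$ this yields, in the sense of distributions,
\begin{equation}\label{eq:wave}
\begin{aligned}
V_{aa}&=V_{rr}-4\rho_1(t-r,z+r)-4\rho_2(t+r,z-r),\\
V_{bb}&=V_{rr}-4\rho_1(t-r,z-r)-4\rho_2(t+r,z+r).
\end{aligned}
\end{equation}

Put $U=-u|_H=\int\psi V\,dr$. Each of its four terms is an average, along a diagonal direction, of a Lipschitz function with bounded mixed derivative. Differentiating in that direction replaces $\psi$ by $\pm\psi'$. It follows that each term is $C^{1,1}$, and so is its derivative in that direction. Thus $U\in C^{1,1}$ near $\Gamma$, and $U_{ab}$ is Lipschitz. By \eqref{eq:wave}, $U_{aa}$ is Lipschitz in $b$ uniformly in $a$, and $U_{bb}$ is Lipschitz in $a$ uniformly in $b$. Consequently $\nabla U$ is differentiable at $(a,b)$, with \eqref{eq:wave} valid there after integration against $\psi$, whenever $a$ and $b$ avoid certain null sets; for $U_a$ only the condition on $a$ is needed, and for $U_b$ only that on $b$.

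On $\Gamma$ we have $\nabla U=0$ and $V=4r^2$. Both $a$ and $b$ are strictly increasing along $\Gamma$.

Suppose that $U_{ab}=0$ on $\Gamma$ for every $\psi$. Differentiate $U_a=0$ along $\Gamma$ with respect to $a$; this is possible almost everywhere, because $b$ is a monotone function of $a$. We get $U_{aa}=0$ for almost every $a$. Since $\rho_i\ge1$, \eqref{eq:wave} gives $\rho_1=1$ almost everywhere just above $\Gamma$. The same argument with $b$ gives $\rho_2=1$ there. So $\varphi=0$ just above $\Gamma$, and we have found points of $O$.

Therefore $U_{ab}\ne0$ on a subarc of $\Gamma$, for some $\psi$. On this subarc the equations $U_a=U_b=0$ show that $a$ and $b$ are bi-Lipschitz functions of each other. So there is a point, which we take as the origin, where $\nabla U$ is differentiable and $\Gamma$ has a tangent $(1,v)$ with $|v|<1$. The Hessian of $U$ at this point is nonzero and annihilates $(1,v)$. Since $u$ is constant on the graph of $\varphi$ and $\partial_su(0)>0$, we obtain
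$$
\varphi(t,z)=-\alpha(z-vt)^2+o(t^2+z^2),\qquad\alpha>0 .
$$

We now expand the mass of $Q(0,r)$. The part of $X$ in this cube lies over $A_r=\{|t|+|\varphi|\le r,\ |z|\le r\}$, and
$$
|A_r|=4r^2-\alpha r^3\int_{-1}^1\bigl((z-v)^2+(z+v)^2\bigr)dz+o(r^3)=4r^2-\alpha\bigl(\tfrac43+4v^2\bigr)r^3+o(r^3).
$$
The functions $r^{-2}\varphi(r\,\cdot)$ converge locally uniformly to $-\alpha(z-vt)^2$, and $N$ is a norm with $N(-v,1)=\frac12(1+v^2)$. By \eqref{eq:theta} and lower semicontinuity,
\begin{align*}
\liminf_{r\to0}r^{-3}\int_{A_r}\bigl(\vartheta(\nabla\varphi)-1\bigr)
&\ge\alpha(1+v^2)\int_{[-1,1]^2}|z-vt|\,dt\,dz\\
&=\alpha(1+v^2)\bigl(2+\tfrac23v^2\bigr).
\end{align*}
Adding the two contributions,
\begin{equation}\label{eq:expansion}
\nu(Q(0,r))\ge4r^2+\tfrac23\alpha(1-v^2)^2r^3+o(r^3).
\end{equation}
This contradicts uniformity and finishes the proof.
\end{proof}

\section{Uniform measures and hexagonal surfaces}\label{sec:hex}

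In this section we prove Proposition \ref{prop:eps}. We need two facts about hexagonal surfaces, which are stated for the choice of signs in \eqref{eq:K} and proved at the end. A {\it hexagonal disc} is the part of such a surface over an open disc in $w^\perp$.

\begin{lemma}\label{lem:branch}
Let $\nu$ be uniform.
\begin{itemize}
\item[(a)] If $Y\subset X$ is a hexagonal disc, $y\in Y$, and the projection of $Q(y,r)$ to $w^\perp$ lies in the base of $Y$, then $\nu(Y\cap Q(y,r))\ge3r^2$.
\item[(b)] Two hexagonal discs in $X$ with the same base are equal or disjoint.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:axis}
A hexagonal surface $Y$ meets each line parallel to a coordinate axis in a convex set. Near an interior point of a segment in $Y$ parallel to an axis, $Y$ coincides with a ridge plane parallel to that axis. If $Y$ is the support of a uniform measure and $0\in Y$, then some coordinate axis meets $Y$ only at $0$.
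\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:eps}]
By compactness it suffices to consider uniform measures $\nu_j\to\nu_0\in\cG$, with supports $X_j\ni0$ and $X_0$, and to show that for large $j$ the set $X_j$ coincides with a standard surface in a fixed neighborhood of $0$. By Proposition \ref{prop:faces} we may assume that each $X_j$ satisfies \eqref{eq:faces}.

If $X_0$ is a coordinate graph, choose coordinates in which it is a graph over the horizontal plane. Otherwise use Lemma \ref{lem:axis} to arrange that the $x_3$-axis meets $X_0$ only at $0$. There is $\ell>0$ such that, with $\Omega=(-3\ell,3\ell)^2$ and $I=[-1,1]$, the set $X_j$ misses $\overline\Omega\times\partial I$ for large $j$. By Proposition \ref{prop:holes}, $X_j\cap(\Omega\times I)$ projects onto $\Omega$. Let $g^+(p)$ and $g^-(p)$ be the largest and the smallest height of a point of this set over $p$. Then $g^+$ and $-g^-$ are upper semicontinuous. From now on, lines and segments in $\Omega$ are parallel to the coordinate axes.

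\smallskip
{\it Step 1. On each line, $g^+$ is quasiconvex and $g^-$ is quasiconcave.} Suppose that the maximum $m$ of $g^+$ on $[a,b]\times\{c\}$ exceeds its values at both endpoints. Apply Proposition \ref{prop:holes} to the projection along the $x_1$-axis, the interval $[a,b]$, and a small neighborhood of $(c,m)$. It gives a point of $X_j$ over this segment at a height slightly above $m$, which is absurd. The other cases are symmetric.

\smallskip
{\it Step 2. Given $\lambda>0$, the following holds for large $j$. If $g^-\le m\le g^+$ on a segment $J\subset[-2\ell,2\ell]^2$ of length $\lambda$, where $m$ is a constant, then $g^-=g^+=m$ at some point of $J$.}

Suppose that this fails along a subsequence, for which $J$ and $m$ converge. The vertical sections of $X_0$ are convex, so $X_0$ contains the limit of $J\times\{m\}$. Over a neighborhood $W$ of the midpoint, $X_0$ is a $1$-Lipschitz graph; in the hexagonal case this is Lemma \ref{lem:axis}. Take $W$ to be a square. Lemma \ref{lem:basic}(a) gives
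\begin{equation}\label{eq:contact}
|W\cap\{g^-<g^+\}|\le\nu_j(W\times I)-|W|\longrightarrow0.
\end{equation}
After translating and decreasing $\lambda$, we may assume that $m=0$, $J=\{0\}\times[-\lambda,\lambda]$ and $[-\lambda,\lambda]^2\subset W$. Over this square $|x_3|\le|x_1|$ on $X_0$. Put $\tau_0=\lambda/100$.

Follow an $x_3$-ray of length $3\tau_0$ from $(0,0,g^+(0,0))$. For large $j$ it ends at a point with $|x_1|>2\tau_0$, say $x_1>2\tau_0$. By \eqref{eq:contact} we can choose $\tau\in[\tau_0,2\tau_0]$ such that $g^-=g^+$ on $\{\tau\}\times[-\lambda,\lambda]$ outside a set of length $o(1)$. The ray crosses $\{x_1=\tau\}$ at a height at least $\tau$. By Step 1, $g^+(\tau,\cdot)\ge\tau$ on $[3\tau_0,\lambda]$ or on $[-\lambda,-3\tau_0]$.

On the other hand, an $x_1$-ray from $(0,b,g^-(0,b))$ crosses $\{x_1=\tau\}$ at a height at most $\tau$, with $|x_2-b|\le\tau$. So the interval $\{g^-(\tau,\cdot)>\tau\}$ has length at most $2\tau$ within $[-\lambda,\lambda]$. We can therefore find an interval $J'$ of length at least $\lambda/4$ at whose endpoints $g^-(\tau,\cdot)=g^+(\tau,\cdot)=\tau$. By Step 1 this equality holds on all of $J'$.

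If $[b-\tau,b+\tau]\subset J'$, the $x_1$-ray just considered crosses $\{x_1=\tau\}$ at height exactly $\tau$, so $g^-(0,b)=0$. Thus $g^-=0$ on a subsegment of $J$ of length $\lambda/5$. Repeating the argument on this subsegment, with $x_3$ reversed, gives a point of it where $g^+=0$ as well.

\smallskip
{\it Step 3. For large $j$, both $g^+$ and $g^-$ are monotone on every segment in $[-\ell,\ell]^2$.} Suppose that $g^+$ is not monotone on such a segment. By Step 1 there are points $a<b<c$ on it with $m:=g^+(b)<\min(g^+(a),g^+(c))$, and then $g^+>m$ on the rest of the line outside $(a,c)$. The interval $\{g^->m\}$ does not contain $b$. So $g^-\le m<g^+$ on $[-2\ell,-\ell]$ or on $[\ell,2\ell]$, contrary to Step 2. The argument for $g^-$ is the same.

\smallskip
{\it Step 4. Horizontal segments.} Suppose that $g^-\le m\le g^+$ on $\{c\}\times[-\ell,\ell]$ for some $m$ and some $|c|\le\ell/10$. By Steps 1 and 2, $g^-=g^+=m$ on $\{c\}\times[-0.9\ell,0.9\ell]$. Let $T=S((c,0),\ell/3)$. Following $(\pm x_1)$-rays to the plane $x_1=c$, we find that $|x_3-m|\le|x_1-c|$ on $X_j\cap(T\times I)$. So this set lies in $Q((c,0,m),\ell/3)$ and has mass at most $|T|$. By Lemma \ref{lem:basic}(a) and (c) it is a $1$-Lipschitz graph over $\inter T$, and we are done. The same applies with $x_1$ and $x_2$ interchanged.

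\smallskip
{\it Step 5. The remaining case.} Now each segment considered in Step 4 contains points $a,b$ with $g^+(a)<g^-(b)$. By Step 3, both $g^+$ and $g^-$ increase along it in the direction from $a$ to $b$. The strict inequality persists on nearby parallel segments, so this direction is the same throughout each of the two families. After sign changes, $g^+$ and $g^-$ are nonincreasing in both variables on $(-\ell/10,\ell/10)^2$.

Over this square let $Y^+$ be the boundary of $\{x_3\le g^+\}$, and let $Y^-$ be the boundary of $\{x_3\ge g^-\}$. We claim that $Y^+\subset X_j$. Let $(p,h)\notin X_j$ with $-1<h<g^+(p)$. Proposition \ref{prop:holes}, applied with the interval $[h,1]$, shows that $g^+>h$ near $p$. The same holds for a slightly larger $h$, so $(p,h)\notin Y^+$. This proves the claim.

If $y\in X_j$ is near $0$ and $\tau$ is small, \eqref{eq:faces} gives a point of $X_j$ which is coordinatewise at least $y+\tau(1,-1,-1)$, and similarly for the other generators of $K$. By monotonicity, $\{x_3\le g^+\}$ is locally stable under the addition of vectors in $K$. Hence no two points of $Y^+$ near $0$ differ by a vector in $\inter K$. The same statements hold for $Y^-$.

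Since $g^\pm(0)\to0$, the sets $Y^+$ and $Y^-$ contain hexagonal discs over one fixed small disc about $0$, and these pass at distance $o(1)$ from $0$. For a fixed small $r$ each of them carries mass at least $3r^2-o(1)$ in $Q(0,r)$, by Lemma \ref{lem:branch}(a). So they intersect, and by Lemma \ref{lem:branch}(b) they are equal. Since $X_j$ lies between them, it coincides with this hexagonal disc in a fixed neighborhood of $0$. The disc extends to an entire hexagonal surface, namely the boundary of its sum with $K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:branch}]
Let $y=0$. The planes $x_i=x_j$ divide space into six open chambers, which project to six sectors of angle $60^\circ$ in $w^\perp$. We show that the part of $Y\cap Q(0,r)$ in each chamber has mass at least $r^2/2$. This implies (a).

On the closed chamber $x_1\ge x_2\ge x_3$ define the continuous map
$$
(\rho,\eta)=\begin{cases}\bigl(x_1,\ \tfrac12(x_2-x_3)\bigr)&\text{if }x_1\ge-x_3,\\[2pt]
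\bigl(-x_3,\ -x_3-\tfrac12(x_1-x_2)\bigr)&\text{if }x_1\le-x_3.\end{cases}
$$
Here $\rho=\|x\|$ and $0\le\eta\le\rho$. Points of $Y$ avoid $\pm\inter K$. So on the wall $x_2=x_3$ they satisfy $x_1\ge-x_3$ and $\eta=0$, while on the wall $x_1=x_2$ they satisfy $x_1\le-x_3$ and $\eta=\rho$. The part of $Y$ in the closed chamber is a graph over a sector. By a degree argument its image contains the triangle $\{0\le\eta\le\rho\le r\}$, which has area $r^2/2$.

The first formula is a $1$-Lipschitz map. The second is the $1$-Lipschitz map $(-x_3,\frac12(x_1-x_2))$ followed by an area preserving linear map. The walls contribute no area, so Lemma \ref{lem:basic}(a) gives the desired bound.

For (b), suppose that $Y$ and $\widetilde Y$ are neither equal nor disjoint. The open set over which they differ then contains an open regular dodecagon with a boundary point over which they agree. We choose the dodecagon so that every second side is parallel to a wall, and we move the common point to $0$. Near $0$ the dodecagon contains two of the six open sectors and an open part of a third. Over these, $\widetilde Y$ is disjoint from $Y$. Hence, for small $r$,
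$$
\nu(Q(0,r))>6\cdot\tfrac12r^2+2\cdot\tfrac12r^2=4r^2,
$$
which is impossible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:axis}]
The points of $Y+K$ lie on or below $Y$, and those of $Y-K$ lie on or above it. So if $0$ and $ce_3$ belong to $Y$, with $c>0$, then $Y$ contains
$$
(-K)\cap(ce_3+K)=\{x_1=-x_2,\ |x_1|\le\min(x_3,c-x_3)\}.
$$
This proves the first two assertions.

Suppose that $Y$ contains $0$ and a nonzero point $c_ie_i$ on each axis. If $c_i>0>c_k$, then $c_ke_k-c_ie_i\in\inter K$, which is excluded. So the $c_i$ have the same sign, say positive. Near $0$ the surface $Y$ then contains the wedge $\{x_1=-x_2,\ |x_1|\le x_3\}$ and its two images under cyclic permutations. These project to three sectors of angle $120^\circ$ which fill $w^\perp$, so they make up all of $Y$ near $0$. On a piece of the plane $x_1=-x_2$ a uniform measure is $dx_1\,dx_3$. So each wedge has mass $r^2$ in $Q(0,r)$, and the total is $3r^2$ instead of $4r^2$.
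\end{proof}

\begin{thebibliography}{99}

\bibitem{bate} D. Bate, Characterising rectifiable metric spaces using tangent spaces. {\it Invent. Math.} 230 (2022), 995--1070.

\bibitem{kp} O. Kowalski and D. Preiss, Besicovitch-type properties of measures and submanifolds. {\it J. Reine Angew. Math.} 379 (1987), 115--151.

\bibitem{lor1} A. Lorent, Rectifiability of measures with locally uniform cube density. {\it Proc. London Math. Soc.} (3) 86 (2003), 153--249.

\bibitem{lor2} A. Lorent, A Marstrand theorem for measures with polytope density. {\it Math. Ann.} 338 (2007), 451--474.

\bibitem{mar} J. M. Marstrand, The $(\varphi,s)$ regular subsets of $n$-space. {\it Trans. Amer. Math. Soc.} 113 (1964), 369--392.

\bibitem{mat} P. Mattila, {\it Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.

\bibitem{mer} A. Merlo, Geometry of $1$-codimensional measures in Heisenberg groups. {\it Invent. Math.} 227 (2022), 27--148.

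\bibitem{pig} A. Pigati, Gaussian rigidity and width of measures, with an application to Preiss's theorem. Preprint, arXiv:2610.20385 (2026).

\bibitem{pre} D. Preiss, Geometry of measures in $\R^n$: distribution, rectifiability, and densities. {\it Ann. of Math.} (2) 125 (1987), 537--643.

\bibitem{wil} B. Wilson, Density properties of sets in finite-dimensional, strictly convex Banach spaces. Preprint (2023).

\end{thebibliography}
\end{document}
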